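\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\operatorname{\mathbb E}}
\renewcommand{\P}{\operatorname{\mathbb P}}
\newcommand{\rmd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bG}{\bm G}
\newcommand{\bA}{\bm A}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bw}{\bm w}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bz}{\bm z}
\newcommand{\bsigma}{\bm\sigma}
\newcommand{\cU}{\mathscr U}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mA}{\mathcal A}
\newcommand{\Par}{\mathsf P}
\newcommand{\sL}{\mathsf L}
\newcommand{\alg}{\alpha_{\mathrm{ALG}}}
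\newcommand{\sat}{\alpha_{\mathrm{SAT}}}
\newcommand{\lbq}{\underline q}
\newcommand{\ubq}{\bar q}
\newcommand{\ba}{\bar a}
\newcommand{\eps}{\varepsilon}

\title{\bf Exact solutions and the algorithmic threshold\\ of the negative spherical perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spherical perceptron asks for a point $\bsigma\in\R^N$ of norm $\sqrt N$ such that $\bG\bsigma\ge\kappa\sqrt N\one$, where $\bG$ is a Gaussian matrix with $\alpha N$ rows. For $\kappa<0$, El Alaoui and Sellke found a feasible point on a smaller sphere, assuming that the model has no overlap gap. We remove the assumption and reach the full sphere. For every $\kappa<0$ we give a polynomial-time algorithm that finds an exact solution whenever $\alpha<\alg(\kappa)$, where $\alg$ is given by a Parisi formula without the monotonicity constraint, and we show that Lipschitz algorithms cannot pass this threshold. For $\kappa$ in an interval $[-h_0,0)$ we prove that there is no overlap gap and that $\alg(\kappa)$ equals the storage capacity, so that the problem is efficiently solvable throughout the satisfiable phase. This fails for very negative margins: the ratio of the capacity to $\alg(\kappa)$ is at least of order $\log|\kappa|$.
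\end{abstract}

\section{Introduction and main result}

Fix $\kappa\in\R$ and $\alpha>0$, and let $\bG$ be an $M\times N$ matrix of independent standard Gaussians, with $M=\lfloor\alpha N\rfloor$. We want to find a point of
\[
\mathrm S_{M,N}(\bG)=\big\{\bsigma\in\R^N:\ \|\bsigma\|_2=\sqrt N,\ \ \bG\bsigma\ge\kappa\sqrt N\one\big\}.
\]
For $\kappa\ge0$ this is a convex problem, and the largest admissible $\alpha$ is given by Gardner's formula \cite{Gar88,ST03,Sto13}. For $\kappa<0$ it is not convex. Franz et al.\ \cite{FPSUZ17} predicted that the capacity is then a threshold $\sat(\kappa)$ defined by a Parisi variational principle, which we recall in Section~\ref{sec:parisi}.

El Alaoui and Sellke \cite{EAS22} considered the set $\Lambda$ of pairs $(\kappa,\alpha)$ with \emph{no overlap gap}, meaning that the Parisi measure is supported on a nontrivial interval $[\lbq,\ubq]$ with $\ubq<1$. For $(\kappa,\alpha)\in\Lambda$, their message passing algorithm finds a vector of norm about $\sqrt{\ubq N}$ that satisfies the inequalities. They left open whether $\Lambda$ is nonempty, whether $\ubq\to1$ at the capacity, and how to reach the sphere of radius $\sqrt N$.

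Several results have appeared since. Write $Z$ for a standard Gaussian and $\mN(x)=\P(Z\ge x)$. Montanari, Zhong and Zhou \cite{MZZ24} showed that as $\kappa\to-\infty$ the capacity is $(1+o(1))\log|\kappa|/\mN(|\kappa|)$, while linear programming succeeds up to $(1+o(1))/\mN(|\kappa|)$. They asked whether this gap is intrinsic. Montanari and Zhou \cite{MZ24} described the reach of two-stage message passing by a stochastic control problem, and gave a dual Parisi-type formula for a fixed first-stage radius and a regular Lipschitz objective. Huang, Sellke and Sun \cite{HSS26} characterized, by a more general control problem, the set $\cM(\alpha)$ of empirical laws of $\bG\bsigma/\sqrt N$ attainable by algorithms with dimension-free Lipschitz dependence on $\bG$. They conjectured that the two classes of algorithms have equal power. On the static side, Parisi formulas for the free energy were proved in \cite{OAI26a,AL26}, and the jamming transition at $\kappa=-1$ was analyzed in \cite{OAI26b}.

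Our main result needs no hypothesis on the Parisi measure. The threshold $\alg(\kappa)$ is defined by the variational formula \eqref{eq:alg} below.

\begin{theorem}\label{thm:main}
Let $\kappa<0$ and $\alpha<\alg(\kappa)$. There is a randomized polynomial-time algorithm which, given $\bG$, returns a point of $\mathrm S_{M,N}(\bG)$ with probability tending to one as $N\to\infty$.
\end{theorem}

This threshold is optimal among Lipschitz algorithms, a class that contains approximate message passing (AMP) and gradient methods run for a bounded time.

\begin{theorem}\label{thm:hard}
Let $\kappa<0$ and $\alpha>\alg(\kappa)$. There is $c>0$ such that $\int(\kappa-x)_+^2\,\nu(\rmd x)\ge c$ for every $\nu\in\cM(\alpha)$.
\end{theorem}

One would most like to solve the problem whenever it has a solution. This is possible for small negative margins, and it is impossible for Lipschitz algorithms at large ones.

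\begin{theorem}\label{thm:compare}
There is an absolute constant $h_0>0$ such that the following holds.
\begin{itemize}
\item[(a)] If $-h_0\le\kappa<0$, then $\alg(\kappa)=\sat(\kappa)$. Thus, with high probability, a solution is found in polynomial time when $\alpha<\sat(\kappa)$, and no solution exists when $\alpha>\sat(\kappa)$.
\item[(b)] As $\kappa\to-\infty$,
\[
\frac1{\mN(|\kappa|)}\le\alg(\kappa)\le\frac{24+o(1)}{\mN(|\kappa|)},
\qquad\text{and}\qquad
\frac{\sat(\kappa)}{\alg(\kappa)}\ge\frac{\log|\kappa|}{24+o(1)}.
\]
\end{itemize}
\end{theorem}

Part (a) rests on a proof of the hypothesis of \cite{EAS22}.

\begin{theorem}\label{thm:nogap}
Let $-h_0\le\kappa<0$. For every $\alpha<\sat(\kappa)$ the Parisi functional has a minimizer, and the support of every minimizer is an interval $[\lbq,\ubq]\subset(0,1)$, possibly a single point. As $\alpha\uparrow\sat(\kappa)$ we have $\ubq\to1$, and eventually $\lbq<\ubq$, so that $(\kappa,\alpha)\in\Lambda$.
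\end{theorem}

Some comments are in order. The algorithm works with real arithmetic, and uses finitely many scalar nonlinearities that depend only on $(\kappa,\alpha)$. Theorems~\ref{thm:main} and~\ref{thm:hard} show that the classes of \cite{MZ24} and \cite{HSS26} have the same threshold for this problem. With Theorem~\ref{thm:compare}(b), they answer the question of \cite{MZZ24} for Lipschitz algorithms. We prove nothing against general polynomial-time algorithms. We also do not compute $h_0$, or locate the margin at which $\alg$ and $\sat$ separate. The numerical study \cite{AMZ25} finds an overlap gap in part of the phase diagram.

The two-stage iteration that we use comes from \cite{EAS22,MZ24}, which build on \cite{Bol14,Mon19}. Dropping the monotonicity of the order parameter, and verifying optimality through a Legendre transform, are ideas from mixed $p$-spin models \cite{AMS21,Sel24,HS25}. To exclude gaps we determine the sign of the second derivative of the stability parameter at its critical points, which is the strategy of Lopatto \cite{Lop26} for the Sherrington--Kirkpatrick model. The estimates that give this sign here are specific to the perceptron.

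Two related works were not available to us. We know \cite{AL26} only from its title and from the account in \cite{CM26}. The title announces results on the capacity and on full replica symmetry breaking, which may overlap with Proposition~\ref{prop:capacity} and Theorem~\ref{thm:nogap}. Also, \cite{HSS26} announces a companion paper on algorithmic satisfiability thresholds.

\section{The Parisi variational formula}\label{sec:parisi}

Throughout, $h=-\kappa>0$, $s=1-t$, $x_-=\max(-x,0)$, and $W$ is a standard Brownian motion. We measure fields from the margin, so the constraint reads $x\ge0$ and the starting point is $h$. Both thresholds are defined through the equation
\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\big(\gamma(t)(\partial_x\Phi)^2+\partial_x^2\Phi\big)=0,\qquad (t,x)\in[0,1)\times\R .
\end{equation}

Let $\cU$ be the set of distribution functions $\gamma$ of probability measures with compact support in $[0,1)$. We call this support the support of $\gamma$, and denote its endpoints by $\lbq\le\ubq$. For $\gamma\in\cU$, put $\lambda(t)=\int_t^1\gamma$, and let $\Phi_\gamma$ solve \eqref{eq:pde} with $\Phi_\gamma(t,x)=\log\mN(-x/\sqrt s)$ for $t\ge\ubq$. As in \cite{EAS22}, set
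\begin{gather*}
\Par_\alpha(\gamma)=\alpha\Phi_\gamma(0,h)+\mathsf S(\gamma),\qquad
\mathsf S(\gamma)=\frac12\int_0^1\Big(\frac1{\lambda(t)}-\frac1{1-t}\Big)\rmd t\ge0,\\
\sat(\kappa)=\sup\Big\{\alpha:\ \inf_{\cU}\Par_\alpha>-\infty\Big\}.
\end{gather*}

Let $\cL$ be the set of all step functions $\gamma:[0,1)\to[0,\infty)$, monotone or not. For $\gamma\in\cL$, put $\lambda(t)=1+\int_t^1\gamma$, and let $\Phi_\gamma$ solve \eqref{eq:pde} with $\Phi_\gamma(1,x)=-x_-^2/2$. We define
\begin{equation}\label{eq:alg}
\boxed{\ \alg(\kappa)=\inf_{\gamma\in\cL}\ \frac{\int_0^1\lambda(t)^{-1}\rmd t}{-2\,\Phi_\gamma(0,h)}\ }
\end{equation}
The choice $\gamma=0$ gives Gardner's value $1/\E(h+Z)_-^2$.

The link between \eqref{eq:alg} and algorithms is the following variant of the control problem of \cite{MZ24}.

\begin{definition}\label{def:control}
A \emph{control} consists of $q\in[0,1]$, a Lipschitz function $F$, and a bounded process $(\phi_t)_{q\le t\le1}$ that is progressively measurable with respect to $\sigma(W_u:q\le u\le t)$. It is \emph{$\alpha$-admissible} if
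\[
\alpha\E F(W_q)^2\le q,\qquad\alpha\E F'(W_q)^2\le1,\qquad\alpha\E\phi_t^2\le1\ \text{ for all }t .
\]
When $q=0$ we take $F=0$. The \emph{output} of the control is $U=W_q+F(W_q)+\int_q^1(1+\phi_t)\rmd W_t$.
\end{definition}

\begin{proposition}\label{prop:dual}
Let $\kappa<0$.
\begin{itemize}
\item[(i)] If $\alpha>\alg(\kappa)$, then $\E(\kappa-U)_+^2$ is bounded away from zero over $\alpha$-admissible controls.
\item[(ii)] For every $\eps>0$, some $\alg(\kappa)$-admissible control has $\E(\kappa-U)_+^2\le\eps$.
\end{itemize}
\end{proposition}

We prove this in Section~\ref{sec:var}. It extends the range of \cite{EAS22}: for $(\kappa,\alpha)\in\Lambda$, the process used there, stopped at $\ubq$ and rescaled, is an $\alpha$-admissible control with $U\ge\kappa/\sqrt{\ubq}$. Hence $\alpha\le\alg(\kappa/\sqrt{\ubq})$.

For an $\alpha$-admissible control and $0\le r\le q$, we will use
\begin{equation}\label{eq:chi}
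F_r(x)=\E F(x+\sqrt{q-r}\,Z),\qquad\chi(r)=q-\alpha\E F(W_q)^2+\alpha\E F_r(W_r)^2 .
\end{equation}
By It\^o's isometry, $0\le\chi'(r)=\alpha\E F_r'(W_r)^2\le\alpha\E F'(W_q)^2\le1$. Since $\chi(q)=q$, we have $\chi(r)\ge r$.

\section{The algorithm}\label{sec:alg}

Let $\bA=\bG/\sqrt N$. The first two stages simulate a control, and the third repairs the remaining violations.

\begin{proposition}\label{prop:amp}
Fix an $\alpha$-admissible control, $\kappa'\in\R$ and $\eps>0$. There is an algorithm using $O(MN)$ operations whose output $\bu$ satisfies, with high probability,
\[
\big|\|\bu\|_2/\sqrt N-1\big|\le\eps,\qquad M^{-1}\|(\kappa'\one-\bA\bu)_+\|_2^2\le\E(\kappa'-U)_+^2+\eps .
\]
\end{proposition}

This is a version of the achievability theorem of \cite{MZ24}. We include a proof because we need convergence of second moments.

\subsection{The message passing iteration}

Let $\bz^0,\bz^1,\dots\in\R^N$ be independent of $\bA$, with $(z_i^\ell)_{\ell\ge0}$ i.i.d.\ over $i$ and centered Gaussian with covariance $\Sigma$. Let $f_\ell:\R^{\ell+1}\to\R$ be smooth Lipschitz functions, applied entrywise, and let $f_{-1}=0$. Starting from $\bu^0=\bz^0$, iterate
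\begin{align*}
\bv^\ell&=\bA\bu^\ell-f_{\ell-1}(\bv^0,\dots,\bv^{\ell-1}),\\
\bu^{\ell+1}&=\bA^\top f_\ell(\bv^0,\dots,\bv^\ell)-\sum_{j\le\ell}\mathrm b_{\ell j}\bu^j+\bz^{\ell+1},
\end{align*}
where $\mathrm b_{\ell j}=N^{-1}\sum_{k\le M}\partial_jf_\ell(v^0_k,\dots,v_k^\ell)$. We use state evolution with side information \cite{JM13,BMN20}. It states that the empirical law of the rows of $(\bv^0,\dots,\bv^\ell)$ converges in probability, in the $2$-Wasserstein distance, to that of a centered Gaussian vector $(V^0,\dots,V^\ell)$, and that
\begin{equation}\label{eq:se}
\langle\bu^\ell,\bu^j\rangle/N\ \longrightarrow\ \E V^\ell V^j=\Sigma_{\ell j}+\alpha\E[f_{\ell-1}(V)f_{j-1}(V)].
\end{equation}

At the price of an arbitrarily small $L^2$ change in $U$, we may assume that $F$ is smooth and $\alpha\E F'(W_q)^2<1$. We may also assume that $\phi$ is constant on each of $n$ intervals of length $\delta=(1-q)/n$, where its value on the $k$-th interval is a bounded smooth Lipschitz function $\phi_k$ of $W_q$ and the first $k-1$ normalized increments of $W$. Indeed, averaging over the previous interval and taking conditional expectations preserves admissibility, and the remaining approximations need only a rescaling by a factor close to one.

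\subsection{Stage I: Finding the root}

Take $\bz^0$ of variance $q$, and independently $\bz^1=\dots=\bz^L$ of variance $q-\alpha\E F(W_q)^2$. Put $f_\ell=F(v^\ell)$ for $\ell<L$. By \eqref{eq:se}, $\E(V^\ell)^2=q$, and $c_\ell=\E V^\ell V^{\ell-1}$ satisfies $c_1=0$ and $c_{\ell+1}=\chi(c_\ell)$. The map $\chi$ is a strict contraction with fixed point $q$. Therefore $\E(V^L-V^{L-1})^2\to0$ as $L\to\infty$.

\subsection{Stage II: Growing to the full sphere}

Write $\xi_k=V^{L+k}$. Let $T$ be a bounded, smooth, odd, $1$-Lipschitz function with $\E(T(Z)-Z)^2$ small. Put $f_L=0$ and
\[
f_{L+k}=\phi_k(v^L,v^{L+1},\dots,v^{L+k-1})\,T(v^{L+k}),\qquad k\ge1 .
\]
For $k\ge0$, take $\bz^{L+k+1}$ independent of everything else, with variance $1-\alpha\E f_{L+k}^2\ge0$. Since $\E T(Z)=0$, induction and \eqref{eq:se} show that the $\xi_k$ are independent standard Gaussians, independent of $V^0,\dots,V^L$.

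Output $\bu=\bu^L+\sqrt\delta\sum_{k=1}^n\bu^{L+k}$. Then $\|\bu\|_2^2/N\to q+n\delta=1$, and the empirical law of $\bA\bu$ converges to the law of
\[
V^L+F(V^{L-1})+\sqrt\delta\sum_{k=1}^n\xi_k+\sqrt\delta\sum_{k=1}^{n-1}\phi_kT(\xi_k).
\]
This is arbitrarily close to $U$ in $L^2$ for suitable $n$, $T$ and $L$. Proposition~\ref{prop:amp} follows.

\subsection{Stage III: Rounding}

\begin{lemma}\label{lem:round}
Let $\kappa<\kappa'<0$ and $\alpha_0<\infty$. There is $\eps>0$ such that for $\alpha\le\alpha_0$ the following holds with high probability. From any $\bu$ with $|\|\bu\|_2/\sqrt N-1|\le\eps$ and $\|(\kappa'\one-\bA\bu)_+\|_2\le\eps\sqrt N$, a point of $\mathrm S_{M,N}(\bG)$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
Let $\Delta=(\kappa'-\kappa)/3$ and $K=\{\by\in\R^M:\|\by\|_2=1,\ \|\by\|_1\le\eps\sqrt N/\Delta\}$. For a standard Gaussian vector $\bm g$ and any $L>0$,
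\[
\sup_{\by\in K}\langle\bm g,\by\rangle\le L\eps\sqrt N/\Delta+\|(|\bm g|-L)_+\|_2 .
\]
Choosing $L$ large and then $\eps$ small makes the expectation at most $\sqrt N/4$. By Gordon's theorem \cite{Gor88}, with high probability $\|\bA^\top\by\|_2\ge1/2$ on $K$.

Let $\bm e=(\kappa'\one-\bA\bu)_+$. We claim that some $\bw$ with $\|\bw\|_2\le2\eps\sqrt N$ satisfies $\bA\bw\ge\bm e-\Delta\one$. Otherwise, separation gives a unit vector $\by\ge0$ with
\[
2\eps\sqrt N\|\bA^\top\by\|_2<\langle\by,\bm e\rangle-\Delta\|\by\|_1\le\eps\sqrt N-\Delta\|\by\|_1 .
\]
Then $\by\in K$ and $\|\bA^\top\by\|_2<1/2$, a contradiction.

The rows of $\bA$ have norm at most $2$ with high probability. So the convex set of $\bw$ with $\|\bw\|_2\le3\eps\sqrt N$ and $\bA(\bu+\bw)\ge(\kappa+\Delta)\one$ contains a ball of constant radius, and the ellipsoid method finds one of its points. Rescaling $\bu+\bw$ to norm $\sqrt N$ gives margin at least $(\kappa+\Delta)/(1-4\eps)$, which exceeds $\kappa$ for small $\eps$.
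\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eta\in(0,1)$ with $(1-\eta)\alg^{-1/2}+\eta\le\alpha^{-1/2}$. If $(q,F,\phi)$ is $\alg$-admissible, then by the triangle inequality in $L^2$ the control
\[
\big(q,\ x\mapsto(1-\eta)F(x)-\eta x,\ (1-\eta)\phi-\eta\big)
\]
is $\alpha$-admissible. Its output is $(1-\eta)U$. Put $\kappa'=(1-\eta)\kappa>\kappa$. Propositions~\ref{prop:dual}(ii) and~\ref{prop:amp} produce a vector satisfying the hypotheses of Lemma~\ref{lem:round}.
\end{proof}

\section{Properties of the variational principle}\label{sec:var}

\subsection{The solution of the Parisi PDE}\label{sec:pde}

Let $\gamma\in\cU$ or $\gamma\in\cL$, and write $\Phi=\Phi_\gamma$. Define
\[
\mu=\gamma/\lambda,\qquad f=\lambda\partial_x\Phi,\qquad Y=x+f,\qquad a=-\lambda\partial_x^2\Phi,\qquad\ba=1-a,\qquad\beta=-\partial_xa .
\]
Let $\sL=\partial_t+\mu f\partial_x+\frac12\partial_x^2$ be the generator of
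\[
\rmd X_t=\gamma(t)\partial_x\Phi(t,X_t)\rmd t+\rmd W_t,\qquad X_0=h .
\]
We write $f_t=f(t,X_t)$, and similarly $Y_t$ and $a_t$, and we put $D_t=\partial_x\Phi(t,X_t)$. Differentiating \eqref{eq:pde} gives
\begin{equation}\label{eq:ident}
\begin{gathered}
\sL\Phi=\tfrac\gamma2(\partial_x\Phi)^2,\qquad\sL\partial_x\Phi=0,\qquad\sL f=-\mu f,\qquad\sL Y=0,\\
\sL a=-\mu a\ba,\qquad\sL\beta=\mu(3a-1)\beta .
\end{gathered}
\end{equation}
In both classes, $\Phi\le0$, $f\ge0$ and $0\le a\le1$. We now justify this and the use of It\^o's formula.

For $\gamma\in\cL$, the solution is given on each step by the Cole--Hopf formula, and is smooth in $x$ for $t<1$. The formula preserves the sign and the monotonicity of $\Phi$. It preserves concavity by Pr\'ekopa's theorem. It also preserves the convexity of $\Phi+x^2/(2\lambda)$, as one sees by completing the square and applying H\"older's inequality.

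For $\gamma\in\cU$ we use \cite[Section 4.1]{EAS22}: on $[0,Q]$ with $Q<1$, the derivative $\partial_x\Phi$ is nonnegative with linear growth, and all higher $x$-derivatives are bounded. Moreover $\Phi$ and these derivatives depend continuously on $\gamma\in\cU_Q=\{\gamma\in\cU:\ubq\le Q\}$ in $L^1$. For $t\ge\ubq$ we have
\begin{equation}\label{eq:mills}
f=\sqrt s\,\mA(z),\qquad a=\mA'(z),\qquad\sqrt s\,\beta=\mA''(z),\qquad z=-x/\sqrt s,
\end{equation}
where $\mA=-\mN'/\mN$ satisfies $0<\mA'<1$ and $\mA''>0$ \cite{Sam53}. The Feynman--Kac formula, applied to $\sL a=-(\mu\ba)a$ and $\sL\ba=(\mu a)\ba$, gives $0<a<1$ at all times. After time $\ubq$, the process $X$ is a Brownian motion conditioned on $X_1>0$. In particular $a_t\to0$ and $f_t\to0$ as $t\to1$.

In both classes, $\rmd Y_t=(1-a_t)\rmd W_t$ and $Y_1=(X_1)_+$. The same holds from any starting point, so $Y\ge0$. Since $X_1\ge h+W_1$ and $\E Y_1=h+f_0$, the identities \eqref{eq:ident} give
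\begin{equation}\label{eq:basic}
f_0\ge\E(h+Z)_-,\qquad\int_0^1\gamma(t)\E D_t^2\,\rmd t\le-2\Phi(0,h).
\end{equation}
The two functions that govern optimality are
\[
G(t)=\E a_t^2,\qquad H(t)=\alpha\E D_t^2-I(t),\qquad\text{where }I(t)=\int_0^t\frac{\rmd u}{\lambda(u)^2}.
\]
Since $\rmd D_t=-(a_t/\lambda)\rmd W_t$, we have
\begin{equation}\label{eq:Hprime}
H'=(\alpha G-1)/\lambda^2 .
\end{equation}
Also $G/\lambda^2$ is nondecreasing, because $\sL(a/\lambda)=\gamma(a/\lambda)^2\ge0$.

Finally, the derivative $\dot\Phi$ of $\Phi_\gamma$ in a direction $\dot\gamma$ solves $\sL\dot\Phi=-\frac12\dot\gamma(\partial_x\Phi)^2$ with zero terminal value; see \cite[Section 4.2]{EAS22}. Hence $\Par_\alpha$ on $\cU_Q$, and
\[
\mathsf J_\alpha(\gamma)=\alpha\Phi_\gamma(0,h)+\frac12\int_0^1\frac{\rmd t}{\lambda(t)}
\]
on $\cL$, both have directional derivative
\begin{equation}\label{eq:variation}
\frac12\int_0^1\dot\gamma(t)H(t)\,\rmd t .
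\end{equation}

\subsection{The upper bound}

We recall the result of \cite{HSS26}. Let $p:[0,1]\to[0,1]$ be nondecreasing and absolutely continuous with $p(1)=1$, and put $r(t)=tp(t)$. Consider progressively measurable processes $b$ and $\sigma$, and let
\begin{equation}\label{eq:hss}
\Xi_t=\int_0^t\sqrt{p'}\,b_u\,\rmd u+\int_0^t\sqrt{r'}\,\sigma_u\,\rmd W_u,\qquad\text{subject to}\quad
\E\Big[b_t^2+\frac{r'(t)}{p(t)}(\sigma_t-1)^2\Big]\le\frac1\alpha .
\end{equation}
By \cite[Theorems 1.5 and 1.13]{HSS26}, the set $\cM(\alpha)$ of laws attainable by Lipschitz algorithms is the $2$-Wasserstein closure of the laws of such $\Xi_1$ with $\sigma\ge0$.

\begin{lemma}\label{lem:weak}
For every $\Xi$ as in \eqref{eq:hss}, every $\gamma\in\cL$ and every $\eta\in(0,1)$,
\[
\frac1\eta\E(\kappa-\Xi_1)_+^2\ge-2\Phi_\gamma(0,h)-\frac1{(1-\eta)\alpha}\int_0^1\frac{\rmd t}{\lambda(t)} .
\]
\end{lemma}

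\begin{proof}
Put $\ell(t)=(1-\eta)p(t)\lambda(r(t))$ and
\[
V(t,y)=\min_x\Big\{\Phi(r(t),x)+\frac{(y-x)^2}{2\ell(t)}\Big\},
\]
with $V=\Phi(r(t),\cdot)$ if $\ell(t)=0$. The minimization is strictly convex because $a\le1$. We have $V(0,h)\le\Phi(0,h)$ and $V(1,y)=-y_-^2/(2\eta)$. At the minimizing $x$, let $D=\partial_x\Phi$ and $z=1+\ell\,\partial_x^2\Phi\in[\eta,1]$. Then
\[
\partial_yV=D,\qquad\partial_y^2V=\frac{z-1}{\ell z},\qquad
\partial_tV=-\frac{r'}2\,\frac{z-1}\ell-\frac{r'\gamma(r)+\ell'}2D^2 .
\]
Since $p\le1$ and $\gamma\ge0$, we have $r'\gamma(r)+\ell'\ge\ell p'/p$. So where $p>0$, the drift of $V(t,h+\Xi_t)$ is at most
\[
\sqrt{p'}\,bD-\frac{\ell p'}{2p}D^2+\frac{r'}{2\ell}\Big(\sigma^2+1-\frac{\sigma^2}z-z\Big)
\le\frac p{2\ell}\Big(b^2+\frac{r'}p(\sigma-1)^2\Big).
\]
On the initial interval where $p=0$, the process is constant. The stochastic integral has mean zero, since $\partial_yV$ has linear growth and $\sup_t|\Xi_t|\in L^2$. Finally $r(t)\le t$, so $p/\ell\le1/((1-\eta)\lambda(t))$. Integrating in $t$ proves the lemma.
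\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard} and Proposition~\ref{prop:dual}(i)]
If $\alpha>\alg$, we can choose $\gamma$ and $\eta$ so that the right side in Lemma~\ref{lem:weak} is positive. The bound passes to Wasserstein limits, which proves Theorem~\ref{thm:hard}.

It remains to write the output of an $\alpha$-admissible control in the form \eqref{eq:hss}. On $[q,1]$ take $p=1$, $b=0$ and $\sigma=1+\phi$. On $[0,q]$, recall \eqref{eq:chi} and parametrize by $r\in[0,q]$:
\[
t=\sqrt{r\chi(r)},\qquad p=\sqrt{r/\chi(r)},\qquad\Xi_t=W_r+p\,F_r(W_r).
\]
Then $r=tp$ and $p\,\chi(r)=t$, while $t=q$ and $p=1$ at $r=q$. The function $p$ is nondecreasing because $\chi\ge r\ge r\chi'$. It is absolutely continuous in $t$ because $r$ is Lipschitz in $t$. We have $\Xi_0=0$: either $\chi(0)>0$ and $p(0)=0$, or $\chi(0)=0$, in which case $p\equiv1$ and $F_0(0)=0$.

After a time change of $W$, the process $\Xi$ has the form \eqref{eq:hss} with $b=\sqrt{p'}F_r(W_r)$ and $\sigma=1+pF_r'(W_r)$. Moreover
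\[
\alpha\E\Big[b^2+\frac{r'}p(\sigma-1)^2\Big]\le p'\chi(r)+p\,r'\chi'(r)=\frac{\rmd}{\rmd t}\big(p\,\chi(r)\big)=1 .
\]
Thus $U=\Xi_1$, and Lemma~\ref{lem:weak} applies.
\end{proof}

The control $q=1$, $F(x)=(\kappa-x)_+$ has $U\ge\kappa$. It is $1/\mN(h)$-admissible, since
\begin{equation}\label{eq:AT}
\E(h+Z)_-^2=\mN(h)\big(1+h^2-h\mA(h)\big)<\mN(h).
\end{equation}
Therefore $\alg(\kappa)\ge1/\mN(h)>1$.

\subsection{Analysis of the extended variational problem}

We prove Proposition~\ref{prop:dual}(ii). The infimum in \eqref{eq:alg} need not be attained, so we work on a finite grid. Fix $\alpha>\alg$. Constants $c,C>0$ in this subsection may depend on $\alpha$ and $h$, but not on the grid size $n$.

\paragraph{Minimizers on a grid.}
Let $\Gamma=\int_0^1\gamma$. Applying It\^o's formula to $\Phi$ along $h+W_t+(L/\Gamma)\int_0^t\gamma$ gives, for $L\ge0$,
\begin{equation}\label{eq:coercive}
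-2\Phi_\gamma(0,h)\le\E(h+L+Z)_-^2+L^2/\Gamma .
\end{equation}
In particular $-2\Phi_\gamma(0,h)\le1$. Since $\mathsf J_{\alg}\ge0$, this yields $2\mathsf J_\alpha\ge-(\alpha-\alg)$.

On the other hand, $\mathsf J_\alpha$ takes a negative value, and it is $L^1$-continuous by \eqref{eq:variation}. So for large $n$, its infimum over functions that are constant on the cells $[k/n,(k+1)/n)$ is at most $-c$. By \eqref{eq:coercive}, $\mathsf J_\alpha(\gamma)\le-c/2$ forces $\lambda(0)\le C$. Hence this infimum is attained at some $\gamma$ with $1\le\lambda\le C$.

By \eqref{eq:variation}, the integral of $H$ over each cell is nonnegative, and it is zero when $\gamma>0$ on the cell. By \eqref{eq:Hprime}, $H'$ is a difference of two monotone functions, and both $\|H'\|_\infty$ and its total variation are at most $\alpha+1$. Consequently:
\begin{itemize}
\item $H\ge-C/n$ everywhere, and $|H|\le C/n$ on the cells where $\gamma>0$;
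\item $H$ is convex on every interval where $\gamma=0$.
\end{itemize}
We also have $-2\Phi(0,h)=\E D_1^2+\int\gamma\E D_t^2$ and $\int\gamma I=\int\lambda^{-1}-I(1)$. Together with $\int\gamma H=0$, these give
\begin{equation}\label{eq:H1}
0<H(1)=-2\mathsf J_\alpha(\gamma)\le\alpha-\alg .
\end{equation}

\paragraph{The first stage.}
Let $t_0=\inf\{t:\gamma(t)>0\}$, with $t_0=1$ if $\gamma\equiv0$. Let $q$ be the first point at which $H_+$ attains its minimum on $[0,t_0]$. Then $X_q=h+W_q$, and
\[
\alpha\E f_q^2-q=\lambda(0)^2H(q)\le\alpha-\alg+C/n .
\]
Here we used \eqref{eq:H1} in the case $\gamma\equiv0$. If $q>0$, then $H'(q)\le0$, that is, $\alpha G(q)\le1$. Let $F=\theta f(q,h+\cdot)$, where $\theta\in[0,1]$ is maximal subject to $\alpha\E F(W_q)^2\le q$. Then $F$ satisfies the conditions of Definition~\ref{def:control}, and
\[
\alpha\E(F(W_q)-f_q)^2\le\alpha-\alg+C/n .
\]

\paragraph{The second stage.}
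Let $t_1=\sup\{t:\gamma(t)>0\}$, with $t_1=q$ if $\gamma\equiv0$. If $t_1>q$, the two properties listed above give $|H|\le C/n$ on $[q,t_1]$. Hence
\[
\int_q^{t_1}(H')^2\,\rmd t=\big[HH'\big]_q^{t_1}-\int_q^{t_1}H\,\rmd H'\le C/n .
\]
On $[t_1,1]$ we have $\lambda=1$ and $H$ is convex, so $\int_{t_1}^1(H')_+\le H(1)+C/n$. By \eqref{eq:Hprime} and \eqref{eq:H1},
\[
\int_q^1(\alpha G-1)_+\,\rmd t\le\alpha-\alg+Cn^{-1/2}.
\]
Take $\phi_t=-a_t/\max(1,\sqrt{\alpha G(t)})$. The resulting control is $\alpha$-admissible, and $\alpha\E(\phi_t+a_t)^2\le(\alpha G(t)-1)_+$. Since
\[
Y_1-h=W_q+f_q+\int_q^1(1-a_t)\,\rmd W_t\ge\kappa,
\]
we obtain $\alpha\E(\kappa-U)_+^2\le2(\alpha-\alg)+Cn^{-1/2}$. Now take $\alpha$ close to $\alg$, and then $n$ large. An $\alpha$-admissible control is also $\alg$-admissible, so the proof is complete. \qed

\subsection{Comparison with the capacity}

We use the upper bound in \cite[Theorem 1]{OAI26a}. For bounded continuous $\varphi$, the quantity $N^{-1}\log\int\exp\big(\sum_k\varphi((\bA\bsigma)_k)\big)\rmd\bsigma$ converges in probability, where $\rmd\bsigma$ is the uniform probability measure on the sphere. For every step function $\gamma\in\cU$, the limit is at most $\alpha\Phi^\varphi_\gamma(0,0)+\mathsf S(\gamma)$, where $\Phi_\gamma^\varphi$ solves \eqref{eq:pde} with terminal value $\varphi$.

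\begin{proposition}\label{prop:capacity}
If $\kappa<0$ and $\alpha>\sat(\kappa)$, then $\mathrm S_{M,N}(\bG)$ is empty with high probability. In particular, $\alg(\kappa)\le\sat(\kappa)$.
\end{proposition}

\begin{proof}
For $\gamma\in\cU$, \eqref{eq:basic} gives
\[
-2\Phi(0,h)\ge\lambda(0)D_0^2=f_0D_0\ge D_0\,\E(h+Z)_- .
\]
By concavity, $\Phi(0,h+\eta)\le(1-C\eta)\Phi(0,h)$, where $C$ depends only on $h$. Hence for small $\eta>0$, the Parisi functional at margin $\kappa-\eta$ and density $\alpha$ is still unbounded below.

Let $K=\{\bx:\|\bx\|_2\le\eps\sqrt N,\ \|\bA\bx\|_\infty\le\eta/2\}$, and let $\bz$ be a standard Gaussian vector. If the rows of $\bA$ have norm at most $2$, \v Sid\'ak's inequality \cite{Sid67} gives $\P_{\bz}(\delta\bz\in K)\ge e^{-N}-e^{-2N}$ for a small constant $\delta$. So the volume of $K$ is at least $e^{-CN}$ times that of the ball of radius $\sqrt N$.

If $\bsigma$ is a solution and $\eps$ is small, the radial projection of $\bsigma+K$ to the sphere consists of solutions at margin $\kappa-\eta$. These therefore have measure at least $e^{-CN}$. Suppose this happens with probability not tending to zero. Apply the quoted bound with $\varphi(x)=-L\min(1,(\kappa-\eta-x)_+)$, and let $L\to\infty$ in the Cole--Hopf formula. We find that the Parisi functional at margin $\kappa-\eta$ is at least $-C$ on step functions, and so on all of $\cU$. This is a contradiction. The last claim follows from Theorem~\ref{thm:main}.
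\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}(b)]
The lower bound on $\alg$ follows from \eqref{eq:AT}. For the upper bound, let $R(t)=\E[(h+Z)_-(h+Z')_-]$, where $Z,Z'$ are standard Gaussians with correlation $t$. For $\gamma\in\cL$ the drift of $X$ is nonnegative, so $0\le\partial_x\Phi(t,x)\le\E(x+\sqrt sZ)_-$. It\^o's formula along $h+W$ gives
\[
-2\Phi_\gamma(0,h)\ge R(1)-\int_0^1\gamma(t)R(t)\,\rmd t .
\]
With $v=(1+t)/2$, the arithmetic--geometric mean inequality and a comparison of Gaussian densities give
\[
R(t)\le\E(h+\sqrt vZ)_-^2\le v^{-1/2}e^{-h^2(1/v-1)/2}R(1)\le\sqrt2\,e^{-h^2s/4}R(1).
\]
Take step approximations of $\gamma(t)=\frac{h^2}{24}e^{h^2s/8}$. Then $\int\gamma R\le\frac{\sqrt2}3R(1)<\frac12R(1)$. Also $\lambda\ge\frac13e^{h^2s/8}$, so $\int\lambda^{-1}\le24/h^2$. Therefore $\alg\le48/(h^2R(1))$, and $h^2R(1)\sim2\mN(h)$ as $h\to\infty$.

Finally, solutions exist for $\alpha\le(1-o(1))\log h/\mN(h)$ by \cite{MZZ24}. By Proposition~\ref{prop:capacity}, this is a lower bound on $\sat$.
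\end{proof}

\section{Absence of an overlap gap}\label{sec:nogap}

In this section $\gamma\in\cU$. Monotonicity of $\gamma$ gives
\[
m:=\mu s\in[0,1].
\]
We will show that $G$ cannot have a maximum of height at least $1/\alpha$ outside the support of a minimizer. The proof needs the shape of $a(t,\cdot)$ on the scale $\sqrt s$, and the fact that the density of $X_t$ is almost nonincreasing on that scale.

\subsection{The shape of the solution}

\begin{lemma}\label{lem:shape}
For all $t<1$ and $x\in\R$,
\begin{equation}\label{eq:shape}
\tfrac54\,a\,\ba^{3/2}\le\sqrt s\,\beta\le\sqrt{a\ba}.
\end{equation}
Moreover $a(t,\cdot)$ decreases from $1$ to $0$, and for an absolute constant $C$,
\begin{equation}\label{eq:fY}
f\le C\sqrt s\,\ba^{-1/2},\qquad Y\le C\sqrt s\,\big(1+\log(1/a)\big).
\end{equation}
\end{lemma}

\begin{proof}
For a smooth positive function $g$ on $(0,1)$, put $\Theta=\beta-g(a)/\sqrt s$. By \eqref{eq:ident},
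\begin{equation}\label{eq:Theta}
\sL\Theta=k\,\Theta+s^{-3/2}g\,R_g,\qquad k=\mu(3a-1)-\frac{g''}{2\sqrt s}\Big(\beta+\frac g{\sqrt s}\Big),
\end{equation}
where $R_g=m\big(3a-1+a\ba g'/g\big)-\frac12-\frac12gg''$.

For $g=\theta\sqrt{a\ba}$ with $\theta\ge1$,
\[
R_g=\frac{m(4a-1)}2+\frac{\theta^2-1+(1-2a)^2}{8a\ba}\ge0 ,
\]
because $(1-2a)^2\ge(1-4a)_+$ and $8a\ba\le2$. The inequality is strict if $\theta>1$. For $g=\theta a\ba^{3/2}$ with $0<\theta\le5/4$,
\[
R_g=\frac{ma-1}2+\frac{\theta^2\ba}2\Big(3a\ba-\frac34a^2\Big)\le\frac\ba2\Big(\frac35\theta^2-1\Big)<0 .
\]

First let $t\ge\ubq$, so that \eqref{eq:mills} holds. The quantities $1-\mA'(z)$ and $\mA''(z)$ are the second and third cumulants of $Z$ conditioned on $Z\ge z$. As $z\to\infty$ they are asymptotic to $z^{-2}$ and $2z^{-3}$. As $z\to-\infty$ we have $\mA''\sim|z|\mA'$, and $\mA'$ has Gaussian decay. Thus $\sqrt s\beta/\sqrt{a\ba}$ tends to $0$ at both ends, and $\sqrt s\beta/(a\ba^{3/2})$ tends to $2$ and $\infty$.

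If the upper bound in \eqref{eq:shape} failed, the first ratio would attain a maximum $\theta>1$. For $g=\theta\sqrt{a\ba}$, the function $\Theta$ would then have a space-time maximum equal to $0$ inside $(\ubq,1)\times\R$. There $\sL\Theta\le0$, contradicting \eqref{eq:Theta}. The lower bound follows in the same way, at a minimum of the second ratio.

Now let $t\le\ubq$. For $g=\sqrt{a\ba}$ we have $g''<0$, so $k\ge-\mu$ on $\{\Theta>0\}$. By the It\^o--Tanaka formula, $e^{Kt}\Theta_+(t,X_t)$ is a bounded submartingale from any starting point, for $K$ large. It vanishes at time $\ubq$, so $\Theta\le0$. For $g=\frac54a\ba^{3/2}$ we have $|g''|\le C\ba^{-1/2}$, and $g''$ is bounded below. By the upper bound just proved and the boundedness of $\beta$, the coefficient $k$ is bounded below on $[0,\ubq]$. The same argument applied to $\Theta_-$ gives $\Theta\ge0$.

The flow $x\mapsto X_{\ubq}$ started at time $t\le\ubq$ has derivative between $\lambda(\ubq)/\lambda(t)$ and $1$. So the Feynman--Kac formulas transfer from \eqref{eq:mills} the limits $a,f\to0$ as $x\to\infty$, and $\ba,Y\to0$ as $x\to-\infty$. Finally, write $f=\int_x^\infty a$ and $Y=\int_{-\infty}^x\ba$, change variables from $x$ to $a$, and use the lower bound in \eqref{eq:shape}. This gives \eqref{eq:fY}.
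\end{proof}

\subsection{The density of the field}

Let $\rho_t$ be the density of $X_t$, and put
\[
l(t)=\lambda(t)/\lambda(0),\qquad\tau(t)=\lambda(t)^2I(t)\ge l(t)^2\,t .
\]

\begin{lemma}\label{lem:density}
Suppose $\lbq>0$, and let $\lbq\le t<1$. Then
\begin{equation}\label{eq:rholow}
\rho_t(x)\ge\frac{e^{-(x-h)^2/(2t)}}{\sqrt{2\pi t}}\,\mN(-x/\sqrt s),
\end{equation}
and, in the sense of distributions,
\begin{equation}\label{eq:score}
\partial_x\rho_t\le\Psi\rho_t,\qquad\text{where }\Psi=\frac{f+hl}\tau-\frac Yt .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi=h+W$. By Girsanov's theorem and \eqref{eq:pde}, the law of $X$ on $[0,t]$ has the following density with respect to the law of $\xi$:
\[
\exp\Big(\gamma(t)\Phi(t,\xi_t)-\int_{[0,t]}\Phi(u,\xi_u)\,\rmd\gamma(u)\Big)\ge e^{\gamma(t)\Phi(t,\xi_t)} .
\]
Since $\gamma$ is nondecreasing, $e^{\gamma(t)\Phi(u,\xi_u)}$ is a supermartingale for $u\ge t$. Its limit as $u\to1$ is at least $\one\{\xi_1>0\}$. This proves \eqref{eq:rholow}.

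For \eqref{eq:score}, take a smooth compactly supported $\omega(t,\cdot)\ge0$, and solve $\sL\omega=-(\mu a+\partial_x\Psi)\omega$ backward on $[\lbq,t]$. The potential is bounded with bounded $x$-derivatives. So by the Feynman--Kac formula, $\omega$ is nonnegative with bounded $x$-derivatives. Using $\sL\partial_x\omega=\partial_x\sL\omega+\mu a\,\partial_x\omega$, we get
\[
\sL(\partial_x\omega+\Psi\omega)=\omega\big[\sL\Psi-\partial_x^2\Psi-\Psi\partial_x\Psi-\mu a\Psi+\mu\beta\big].
\]
Put $E=(f+hl)/\tau\ge0$. From $\tau'=1-2\mu\tau$ and \eqref{eq:ident}, at time $u$,
\[
\sL\Psi=\Big(\mu-\frac1\tau\Big)E+\frac Y{u^2},\qquad
\partial_x\Psi=-\frac a\tau-\frac\ba u,\qquad
\partial_x^2\Psi=\Big(\frac1\tau-\frac1u\Big)\beta .
\]
The bracket therefore factors as
\[
\Big(\mu+\frac1u-\frac1\tau\Big)\Big(\beta+\ba E+\frac{aY}u\Big).
\]
The second factor is nonnegative. For the first, the function $\lambda I$ vanishes at $0$ and is concave, because its derivative $1/\lambda-\gamma I$ has differential $-I\,\rmd\gamma\le0$. So $\lambda I\ge u(1/\lambda-\gamma I)$. This reads $\tau\ge u(1-\mu\tau)$, which says that the first factor is nonnegative.

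Thus $\E(\partial_x\omega+\Psi\omega)(u,X_u)$ is nondecreasing in $u$. At $u=\lbq$ we have $X_u\sim N(h,u)$ and $\Psi=(h-x)/u$, so it vanishes by Gaussian integration by parts. Its nonnegativity at $u=t$ is \eqref{eq:score}.
\end{proof}

\subsection{A one-dimensional inequality}

\begin{lemma}\label{lem:oned}
There is an absolute constant $a_1\in(\frac12,1)$ with the following property. Let $P$ be a $C^1$ function on $(0,1)$ with $\frac54a\ba^{3/2}\le P(a)\le\sqrt{a\ba}$. Then for all $m\in[0,1]$ and $a_0\in(0,\frac12]$,
\[
\mathcal I:=\int_{a_0}^{a_1}\Big[PP'^2+m(12a-6)P+6m^2\frac{(a\ba)^2}P\Big]\rmd a\ge\frac1{2000}.
\]
\end{lemma}

\begin{proof}
Write $n=a\ba$. Terms $o(1)$ tend to zero as $a_1\to1$, uniformly in $P$, $m$ and $a_0$. Since $12a-6=-6n'$,
\[
\int_{a_0}^{a_1}(12a-6)P=\int_{a_0}^{a_1}(6n-3P)P'+\Big[\tfrac32P^2-6nP\Big]_{a_0}^{a_1}.
\]
For $0\le P\le\sqrt n$ we have $\frac32P^2-6nP\le(\frac32n-6n^{3/2})_+\le\frac1{72}$. So the boundary term is at least $-\frac1{72}-o(1)$. Completing the square with $\frac56PP'^2$ gives
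\[
\mathcal I\ge\frac16\int_{a_0}^{a_1}PP'^2-\frac m{72}+\frac65m^2\int_{a_0}^{a_1}k(P)-o(1),\qquad k(P)=9n-\frac94P-\frac{4n^2}P .
\]

By Cauchy--Schwarz,
\[
\int_{1/2}^{a_1}PP'^2=\frac49\int_{1/2}^{a_1}\big((P^{3/2})'\big)^2\ge\frac89P(\tfrac12)^3-o(1),
\]
and $\frac89P(\frac12)^3\ge\frac89\big(\frac54\,2^{-5/2}\big)^3>0.009$.

For $a\ge\frac12$, let $P_-\le P_+$ be the two bounds on $P$. The function $k$ is concave in $P$, and
\[
k(P_+)-k(P_-)=(P_+-P_-)\big(\tfrac{16}5\sqrt a-\tfrac94\big)\ge0 .
\]
So $k(P)\ge k(P_-)$, and
\[
\int_{1/2}^1k(P_-)=\int_{1/2}^1\Big(9a\ba-\frac{45}{16}a\ba^{3/2}-\frac{16}5a\ba^{1/2}\Big)\rmd a
=\frac34-\frac1{\sqrt2}\Big(\frac{81}{448}+\frac{56}{75}\Big)>0.094 .
\]

For $a\le\frac12$ we have $u:=P/n\ge\frac78$, and $k=n(9-\frac94u-\frac4u)$. This is positive for $u\in[\frac78,2]$. For $u\ge2$, we have $k\ge7n-\frac94\sqrt n\ge-\frac{81}{448}$, and the middle expression is positive when $a\ge\frac18$. Hence $\int_{a_0}^{1/2}k\ge-\frac{81}{8\cdot448}>-0.023$.

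Altogether, $\mathcal I\ge0.0015-m/72+0.085m^2-o(1)\ge0.0009-o(1)$.
\end{proof}

\subsection{Convexity at a maximum}

\begin{proposition}\label{prop:convex}
There is an absolute constant $h_0\in(0,1]$ such that the following holds for $h\le h_0$ and $\alpha>0$. Let $\gamma\in\cU$ satisfy $q:=\lbq>0$ and $H(q)=0$. Let $t\in(q,1)$ lie outside the support of $\gamma$, and suppose that $G(t)=\max_{[q,t]}G\ge1/\alpha$. Then $G''(t)>2\mu(t)G'(t)$.
\end{proposition}

\begin{proof}
Here $c,C>0$ are absolute constants.

\emph{Step 1: derivatives of $G$.} Near $t$ the function $\gamma$ is constant, so $\mu'=\mu^2$. By \eqref{eq:ident},
\[
\sL\beta^2=(\partial_x^2a)^2+2\mu(3a-1)\beta^2,\qquad
\sL(a^2\ba)=-\mu a^2\ba(2-3a)+(1-3a)\beta^2 .
\]
Since $G'=\E[\beta^2-2\mu a^2\ba]$, it follows that
\begin{equation}\label{eq:J}
G''-2\mu G'=\E\, j(X_t),\qquad j=(\partial_x^2a)^2+\mu(12a-6)\beta^2+6\mu^2(a\ba)^2 .
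\end{equation}

\emph{Step 2: the scale $\sqrt s$ is small compared with $\sqrt\tau$.} Since $G\le1$, we have $\alpha\ge1$. The condition $H(q)=0$ reads $\alpha\E f_q^2=q$. Also $\E f_q=f_0\ge c$ by \eqref{eq:basic}, so $q\ge f_0^2\ge c$. Gaussian integration by parts and $X_q=Y_q-f_q$ give
\[
q\E a_q=\E[(h-X_q)f_q]=hf_0+\E f_q^2-\E[Y_qf_q]\le hf_0+q/\alpha .
\]
Hence $\E a_q-1/\alpha\le Ch$.

By \eqref{eq:ident}, $(\E a_u/\lambda)'=G\cdot(1/\lambda)'$. Integrate this over $[q,t]$ and use $G\le G(t)$ to get
\[
\E[a_t\ba_t]=\E a_t-G(t)\le l(t)\big(\E a_q-G(t)\big)\le Ch\,l(t).
\]
For a lower bound, consider the set where $\frac13\le a(t,x)\le\frac23$. By \eqref{eq:shape} it is an interval of length at least $c\sqrt s$. On it, $|x|=|Y-f|\le C\sqrt s$ by \eqref{eq:fY}, so $\rho_t\ge c$ by \eqref{eq:rholow}. Therefore $\E[a_t\ba_t]\ge c\sqrt s$.

Combining the two bounds with $l^2\le\tau/t\le C\tau$ gives $s\le Ch^2\tau$. With $E=(f+hl)/\tau$ and \eqref{eq:fY}, we conclude that
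\begin{equation}\label{eq:small}
0\le\sqrt s\,E\le Ch^2\,\ba^{-1/2}.
\end{equation}

\emph{Step 3: positivity.} Let $w=\exp\int E\,\rmd x$, normalized so that $w=1$ where $a=\frac12$. Since $\Psi\le E$, the function $\rho_t/w$ is nonincreasing by \eqref{eq:score}. Decompose it into its superlevel sets, which are half-lines. It then suffices to show that
\[
\int_{\{a>a_0\}}w\,j\,\rmd x>0\qquad\text{for every }a_0\in[0,1).
\]
For $a_0\ge\frac12$ this is clear, since $j>0$ where $a\ge\frac12$.

Let $0<a_0<\frac12$, and regard $P=\sqrt s\,\beta$ as a function of $a$. Under the change of variables from $x$ to $a$, the measure $s^{3/2}j\,\rmd x$ becomes the integrand of Lemma~\ref{lem:oned}. That integrand is nonnegative for $a\ge\frac12$, and is at least $-6P\ge-3$ everywhere. By \eqref{eq:small} and \eqref{eq:shape}, we have $w\ge w_0:=e^{-Ch^2}$ for $a\le a_1$, and $1\le w\le a^{-Ch^2}$ for $a\le\frac12$. Therefore, for small $h$,
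\[
s^{3/2}\int_{\{a>a_0\}}w\,j\,\rmd x\ge w_0\,\mathcal I-3\int_0^{1/2}\big(a^{-Ch^2}-w_0\big)\rmd a\ge\frac1{2000}-C'h^2 .
\]
This is positive when $h\le h_0$. The bound is uniform in $a_0$, so it also covers $a_0=0$.
\end{proof}

\subsection{Minimizers of the Parisi functional}

Suppose $\gamma$ minimizes $\Par_\alpha$ on $\cU_Q$. Apply \eqref{eq:variation} in the directions $\one_{[r,1]}-\gamma$. This shows that the support of $\gamma$ consists of minimizers of $r\mapsto\int_r^QH$ on $[0,Q]$. Since $H(0)=\alpha D_0^2>0$, we get $\lbq>0$. If $\gamma$ minimizes over all of $\cU$, we may take $Q>\ubq$. The first and second order conditions, with \eqref{eq:Hprime}, then give
\begin{equation}\label{eq:opt}
H=0\quad\text{and}\quad\alpha G\le1\qquad\text{on the support of }\gamma .
\end{equation}

\begin{lemma}\label{lem:exist}
If $\kappa<0$ and $\alpha<\sat(\kappa)$, then $\Par_\alpha$ attains its infimum on $\cU$.
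\end{lemma}

\begin{proof}
By compactness, $\Par_\alpha$ has a minimizer $\gamma$ on $\cU_Q$. We show that $\ubq\le T_1$ for some $T_1<1$ that does not depend on $Q$. This implies the lemma. All constants below are independent of $Q$.

Fix $\alpha'\in(\alpha,\sat)$. We have $\Par_{\alpha'}(\gamma)\ge-C$ and $\Par_\alpha(\gamma)\le\Par_\alpha(1)\le0$. Hence $-\Phi(0,h)\le C$ and $\mathsf S(\gamma)\le C$. If $\gamma(T)<\frac12$, then
\[
\mathsf S(\gamma)\ge\frac14\int_0^T\frac{T-t}{(1-t)^2}\,\rmd t,
\]
which diverges as $T\to1$. So $\gamma(T_0)\ge\frac12$ for some fixed $T_0\in(\frac12,1)$. Since $\E D_t^2$ is nondecreasing, \eqref{eq:basic} gives $\E D_t^2\le C/s$ and $\E f_t^2\le Cs$ for $t\ge T_0$.

For such $t$ and small $\delta>0$,
\[
G(t)\le\P(|X_t|\le\delta)+\P(X_t<-\delta)+a(t,\delta).
\]
By Girsanov's theorem and \eqref{eq:basic}, the law of $X_t$ has relative entropy at most $C$ with respect to $N(h,t)$. So the first term is at most $C/\log(1/\delta)$. Since $Y\ge0$, the second is at most $\P(f_t>\delta)\le Cs/\delta^2$. Since $x\le Y$, \eqref{eq:fY} bounds the third by $e^{1-\delta/(C\sqrt s)}$.

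Hence $\alpha G\le\frac12$ on $[T,1)$ for some fixed $T\ge T_0$. On this interval $H'\le-1/(2s^2)$, and $H(T)\le C$. So $H<0$ on $[T_1,1)$ for some fixed $T_1<1$. Then $\int_r^QH$ is strictly increasing in $r\ge T_1$, which gives $\ubq\le T_1$.
\end{proof}

\begin{proposition}\label{prop:min}
Let $h\le h_0$ and $\alpha>0$, and let $\gamma$ minimize $\Par_\alpha$ on $\cU$. Then $\alpha G\le1$ on $[\lbq,1)$, and the support of $\gamma$ is an interval. Moreover
\begin{equation}\label{eq:control}
q=\lbq,\qquad F=f(\lbq,h+\cdot),\qquad\phi_t=-a_t
\end{equation}
is an $\alpha$-admissible control with $U\ge\kappa$.
\end{proposition}

\begin{proof}
The function $G$ is continuous and tends to $0$ as $t\to1$. Suppose its maximum on $[\lbq,1)$ exceeded $1/\alpha$. By \eqref{eq:opt}, the maximum would be attained at a point $t>\lbq$ outside the support. There $G'(t)=0$ and $G''(t)\le0$, contradicting Proposition~\ref{prop:convex}.

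So $\alpha G\le1$, and $H$ is nonincreasing on $[\lbq,1)$. Since $H(\lbq)=H(\ubq)=0$, we get $\alpha G\equiv1$ on $[\lbq,\ubq]$ whenever $\lbq<\ubq$. A point of this interval outside the support would again contradict Proposition~\ref{prop:convex}.

Finally, $H(\lbq)=0$ gives $\alpha\E F(W_q)^2=q$. The other two conditions of Definition~\ref{def:control} follow from $\alpha G\le1$, and $U=Y_1-h\ge\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}(a)]
Let $\alpha<\sat$. Lemma~\ref{lem:exist} and Proposition~\ref{prop:min} give an $\alpha$-admissible control with $U\ge\kappa$. So $\alpha\le\alg$ by Proposition~\ref{prop:dual}(i), and hence $\sat\le\alg$. The remaining assertions follow from Proposition~\ref{prop:capacity} and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogap}]
The first assertion follows from Lemma~\ref{lem:exist} and Proposition~\ref{prop:min}.

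Suppose that $\ubq$ stays bounded away from $1$ along minimizers for a sequence $\alpha_k\uparrow\sat$. By compactness, there is a minimizer at $\alpha=\sat$, which is finite because $\sat\le1/\E(h+Z)_-^2$ \cite[Section 2]{EAS22}. Consider its control \eqref{eq:control}. Since $G(t)\to0$, we have $\|\phi_t\|_{L^2}\le\frac12\alpha^{-1/2}$ on some final interval $[1-\delta,1]$.

Choose $\theta\in(0,1)$ with $1-\theta\le\frac12\alpha^{-1/2}$, and slow down the martingale $Y$ on that interval by the factor $\theta^2$. Its diffusion coefficient becomes $\theta(1+\phi)$, which is still within $\alpha^{-1/2}$ of $1$ in $L^2$. The total time becomes $T=1-\delta+\delta/\theta^2>1$. Brownian scaling now gives an $\alpha$-admissible control with $U\ge\kappa':=\kappa/\sqrt T>\kappa$.

Apply Proposition~\ref{prop:amp} to this control, and then add $\eta N$ independent rows to $\bG$. With high probability, they add at most $2\eta N$ to $\|(\kappa'\one-\bA\bu)_+\|_2^2$. For small $\eta$, Lemma~\ref{lem:round} produces a solution at density $\sat+\eta$. This contradicts Proposition~\ref{prop:capacity}, so $\ubq\to1$.

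Suppose finally that $\lbq=\ubq$ along a sequence $\alpha_k\uparrow\sat$. Then $\lbq\to1$, so \eqref{eq:mills} gives $f(\lbq,x)\to x_-$, and $a(\lbq,x)\to\one\{x<0\}$ for $x\ne0$. Passing to the limit in \eqref{eq:opt} yields $\sat\E(h+Z)_-^2=1$ and $\sat\,\mN(h)\le1$. These two relations are incompatible by \eqref{eq:AT}.
\end{proof}

\begin{thebibliography}{FPSUZ17}
\small
\bibitem[AL26]{AL26} P.~M. Aronow and P. Lopatto. The negative spherical perceptron: capacity, isostatic jamming, and full replica symmetry breaking. Preprint, 2026.
\bibitem[AMS21]{AMS21} A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.} 49, 2021.
\bibitem[AMZ25]{AMZ25} B.~L. Annesi, E.~M. Malatesta and F. Zamponi. Exact full-RSB SAT/UNSAT transition in infinitely wide two-layer neural networks. \emph{SciPost Phys.} 18, 118, 2025.
\bibitem[BMN20]{BMN20} R. Berthier, A. Montanari and P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. \emph{Inf. Inference} 9, 2020.
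\bibitem[Bol14]{Bol14} E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325, 2014.
\bibitem[CM26]{CM26} H.-B. Chen and J.-C. Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870.
\bibitem[EAS22]{EAS22} A. El Alaoui and M. Sellke. Algorithmic pure states for the negative spherical perceptron. \emph{J. Stat. Phys.} 189, 2022. Section numbers refer to the October 2020 arXiv version.
\bibitem[FPSUZ17]{FPSUZ17} S. Franz, G. Parisi, M. Sevelev, P. Urbani and F. Zamponi. Universality of the SAT-UNSAT (jamming) threshold in non-convex continuous constraint satisfaction problems. \emph{SciPost Phys.} 2, 019, 2017.
\bibitem[Gar88]{Gar88} E. Gardner. The space of interactions in neural network models. \emph{J. Phys. A} 21, 1988.
\bibitem[Gor88]{Gor88} Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1317, 1988.
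\bibitem[HS25]{HS25} B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. \emph{Comm. Pure Appl. Math.} 78, 2025.
\bibitem[HSS26]{HSS26} B. Huang, M. Sellke and N. Sun. Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416.
\bibitem[JM13]{JM13} A. Javanmard and A. Montanari. State evolution for general approximate message passing algorithms, with applications to spatial coupling. \emph{Inf. Inference} 2, 2013.
\bibitem[Lop26]{Lop26} P. Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.
\bibitem[Mon19]{Mon19} A. Montanari. Optimization of the Sherrington--Kirkpatrick Hamiltonian. \emph{FOCS}, 2019.
\bibitem[MZ24]{MZ24} A. Montanari and K. Zhou. Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? arXiv:2406.02970.
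\bibitem[MZZ24]{MZZ24} A. Montanari, Y. Zhong and K. Zhou. Tractability from overparametrization: the example of the negative perceptron. \emph{Probab. Theory Related Fields} 188, 2024.
\bibitem[OAI26a]{OAI26a} OpenAI. The free energy of the spherical random perceptron. Preprint, \url{github.com/openai/math}, September 2026.
\bibitem[OAI26b]{OAI26b} OpenAI. Microscopic jamming in the negative spherical perceptron. Preprint, \url{github.com/openai/math}, September 2026.
\bibitem[Sam53]{Sam53} M.~R. Sampford. Some inequalities on Mill's ratio and related functions. \emph{Ann. Math. Statist.} 24, 1953.
\bibitem[Sel24]{Sel24} M. Sellke. Optimizing mean field spin glasses with external field. \emph{Electron. J. Probab.} 29, 2024.
\bibitem[Sid67]{Sid67} Z. \v Sid\'ak. Rectangular confidence regions for the means of multivariate normal distributions. \emph{J. Amer. Statist. Assoc.} 62, 1967.
\bibitem[ST03]{ST03} M. Shcherbina and B. Tirozzi. Rigorous solution of the Gardner problem. \emph{Comm. Math. Phys.} 234, 2003.
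\bibitem[Sto13]{Sto13} M. Stojnic. Another look at the Gardner problem. arXiv:1306.3979.
\end{thebibliography}

\end{document}
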